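# The Gillet–Soulé conjecture on regularized determinants: a proof for curves and a disproof in every higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gillet and Soulé conjectured in 1992 that the regularized determinants of the Dolbeault complex of a holomorphic vector bundle remain bounded above as the Hermitian metric on the bundle varies. We prove this for every bundle on every compact Riemann surface, with a bound that depends on the bundle only through its rank. On the round projective line we find the exact maximum for every bundle. In dimension at least two, we show that the conjecture fails for every compact Kähler manifold, every bundle and every degree.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $d$. Let $E$ be a holomorphic vector bundle of rank $r\ge1$ with a smooth Hermitian metric $h$, and put $\square=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$. For $1\le q\le d$, let $D_q(E,h)$ be the zeta-regularized determinant of $\square$ on the exact forms
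$$\mathcal E^q=\bar\partial A^{0,q-1}(X,E).$$
For $d=1$ we write $D=D_1=\det'(\bar\partial^*\bar\partial)$.

**Conjecture** (Gillet–Soulé [GS1, §4.1.6], [GS2, §1.1]). *For fixed $(X,\omega)$, $E$ and $q$, one has $\sup_hD_q(E,h)<\infty$.*

The conjecture arose from the search for lower bounds on arithmetic Betti numbers. A stronger version [GS2, §1.2.4] asks for a bound that is also independent of the holomorphic structure of $E$.

### Previous results

- Gillet and Soulé [GS2] proved the conjecture for line bundles on curves with $h^0+h^1\le2$, and for rotation-invariant metrics on line bundles over $\mathbb P^1$.
- Fang [F] treated all metrics on line bundles over $\mathbb P^1$. Berman [B1] proved Fang's conjecture that the Fubini–Study metric is the maximizer.
- In positive genus and large degree, Berman [B2] proved the relevant Moser–Trudinger inequality with a constant slightly larger than the conjecture requires.
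- For flat unitary bundles on curves, Miyaoka obtained $\log D\le Cr$; see [S, Proposition 3]. For a bundle without cohomology, boundedness amounts to the known lower bound for Donaldson's functional [Do].
- In higher dimension there are bounds for the analytic torsion, an alternating product of the $D_q$, on restricted classes of metrics over certain Fano and toric manifolds [B1, H].

To my knowledge the conjecture was open even for line bundles on elliptic curves, and no counterexample was known.

### New results

**Theorem A.** *Let $d=1$. There are constants $C,C'$, depending only on $(X,\omega)$, such that every Hermitian holomorphic bundle $(E,h)$ of rank $r$, with $m_i=\dim H^i(X,E)$, satisfies*
$$\log D(E,h)\le C(r+m_0+m_1)-\frac12\sum_{i=0}^1m_i\log\Big(1+\frac{m_i}r\Big)\le C'r .$$

This proves the stronger version of the conjecture for curves. The coefficient $\frac12$ is optimal: powers of a positive line bundle have $\log D=-\frac12m_0\log m_0+O(m_0)$ by [BV].

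**Theorem B.** *On the round $\mathbb P^1$, every Hermitian metric $h$ on $E=\bigoplus_i\mathcal O(a_i)$ satisfies*
$$D(E,h)\le\prod_iD(\mathcal O(a_i),h_{FS}).$$
*Thus the direct sum of the Fubini–Study metrics is a maximizer.*

**Theorem C.** *Let $d\ge2$, and let $(X,\omega)$ and $(E,h_0)$ be arbitrary. There are smooth real functions $\varphi_n$ and constants $c_q>0$ such that, for all $1\le q\le d$,*
$$\log D_q(E,e^{-\varphi_n}h_0)\sim\begin{cases}c_q\,n^{5d}\log n&d\text{ even},\\ c_q\,n^{5d}&d\text{ odd}.\end{cases}$$

### Method

Our method has features in common with Aldana's work on surfaces with cusps [A]. She measures a determinant relative to a model operator, controls relative heat traces on a universal cover, and studies extremals through a Polyakov formula.

On a curve, the main difficulty is the cohomology of $E$. We cancel each zero mode by coupling it to a model bundle concentrated near a point. A Polyakov formula computes the resulting relative determinant exactly.

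In higher dimension we compare with constant-curvature models. As in [A], a uniform local expansion handles one side of a cutoff and an operator estimate handles the other. Here the cutoff is in time.

### Conventions

Norms on forms come from the Riemannian metric, so $\square$ is half the Laplacian on functions. Other conventions amount to rescaling $\omega$.

Call a continuous function $\theta$ on $(0,\infty)$ *admissible* if $\theta(t)=\sum_{j=0}^da_jt^{j-d}+O(t)$ as $t\to0$ and $\int_1^\infty|\theta|\,dt/t<\infty$. With $\gamma$ denoting Euler's constant, put $a(\theta)=a_d$ and
$$\Lambda(\theta)=-\gamma a_d+\sum_{j<d}\frac{a_j}{d-j}-\int_0^1\Big(\theta-\sum_{j=0}^da_jt^{j-d}\Big)\frac{dt}t-\int_1^\infty\theta\,\frac{dt}t.\tag{1}$$
The Mellin transform gives $\log D_q=\Lambda(Z_q)$, where $Z_q(t)=\operatorname{Tr}(e^{-t\square}|_{\mathcal E^q})$. For $c>0$,
$$\Lambda(\theta(c\,\cdot))=\Lambda(\theta)+a(\theta)\log c.\tag{2}$$

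## 2. Relative determinants on a curve

In Sections 2 and 3, $X$ is a curve of genus $g$ with canonical bundle $K$. Positive constants $c,C$ depend only on $(X,\omega)$.

Put $E^\vee=E^*\otimes K$. Serre duality gives a conjugate-linear pointwise isometry between sections of $E^\vee$ and $E$-valued $(0,1)$-forms. It intertwines the Laplacians, so $D(E^\vee)=D(E)$.

Let $P_0,P_1$ be the harmonic projections in degrees $0$ and $1$, and let
$$I(E)=\frac i{2\pi}R^E+\frac12c_1(TX,\omega)\operatorname{Id}_E$$
be the local index density. Thus $\int\operatorname{tr}I(E)=\chi(E)$.

The following Polyakov formula is the standard anomaly formula of [Q, BGS].

**Lemma 1.** *For a smooth family of metrics $h_u$ with $\psi=h_u^{-1}\dot h_u$,*
$$\frac d{du}\log D(E,h_u)=\operatorname{Tr}(\psi P_0)-\operatorname{Tr}(\psi P_1)-\int_X\operatorname{tr}\big(\psi I(E,h_u)\big).$$

*Proof.* The derivative of $\bar\partial^*$ is $[\bar\partial^*,\psi]$. By Duhamel's formula, $\partial_uZ_1(t)=-tS'(t)$, where
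$$S(t)=\operatorname{Tr}\psi(e^{-t\square_0}-P_0)-\operatorname{Tr}\psi(e^{-t\square_1}-P_1).$$
The function $S$ decays exponentially at infinity. The local index theorem gives
$$S(t)=\int\operatorname{tr}(\psi I)-\operatorname{Tr}(\psi P_0)+\operatorname{Tr}(\psi P_1)+O(t).$$
Finally, $\Lambda(-tS')=-S(0)$. ∎

Consider an exact sequence $0\to F\to W\to E\to0$, where $F$ and $E$ carry the metrics induced from $W$. In the smooth orthogonal splitting,
$$\bar\partial_W=\begin{pmatrix}\bar\partial_F&\beta\\0&\bar\partial_E\end{pmatrix},\qquad\beta\in A^{0,1}(\operatorname{Hom}(E,F)).$$
Conversely, on a curve every $\beta$ defines such an extension. If $\pi_F$ is the orthogonal projection onto $F$, the curvature formula for a subbundle reads
$$\operatorname{tr}(\pi_FI(W))=\operatorname{tr}I(F)+\frac1{2\pi}|\beta|^2dA.\tag{3}$$

**Lemma 2.** *Suppose the connecting map $\delta:H^0(E)\to H^1(F)$ is an isomorphism. Then*
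$$\frac{D(W)}{D(F)D(E)}=\det(\delta^*\delta)\,e^{-\|\beta\|^2/2\pi}.$$
*Cohomology carries its $L^2$ metric, and an empty determinant equals $1$.*

*Proof.* Let $m=h^0(E)=h^1(F)$. For $\tau>0$, let $W_\tau$ be the extension defined by $\tau\beta$. It is isometrically isomorphic to $W$ with the metric $\tau^2h_F\oplus h_E$.

The holomorphic sections of $F$ are holomorphic in $W_\tau$, and the harmonic $(0,1)$-forms of $E$ are harmonic in $W_\tau$. By the long exact sequence, these exhaust the two kernels. Apply Lemma 1 with $u=\log\tau^2$ and $\psi=\pi_F$, and use (3):
$$\frac d{du}\log D(W_\tau)=h^0(F)-\chi(F)-\frac{\tau^2\|\beta\|^2}{2\pi}.$$
Hence $D(W_\tau)=A\tau^{2m}e^{-\tau^2\|\beta\|^2/2\pi}$ for a constant $A$.

At $\tau=0$ the kernel on sections is $H^0(F)\oplus H^0(E)$. By second-order perturbation theory, the eigenvalues issuing from zero are, up to $o(\tau^2)$, equal to $\tau^2$ times those of
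$$P_0\beta^*\big(1-\bar\partial(\bar\partial^*\bar\partial)^{-1}\bar\partial^*\big)\beta P_0=P_0\beta^*P_1\beta P_0=0\oplus\delta^*\delta.$$
Here all operators refer to $\tau=0$, and the inverse is taken off the kernel. The remaining spectrum stays away from zero. Its regularized determinant is therefore continuous at $\tau=0$, with value $D(F)D(E)$. So $A=D(F)D(E)\det(\delta^*\delta)$. ∎

Call $W$ *acyclic* if $H^0(W)=H^1(W)=0$. The next lemma combines Donaldson's convexity argument with the covering argument behind Miyaoka's bound.

**Lemma 3.** *Every acyclic Hermitian bundle $W$ satisfies $\log D(W)\le C\operatorname{rk}W$.*

*Proof.* Every subbundle $F\subset W$ has $H^0(F)=0$, so $\chi(F)\le0$. If a nonzero proper subbundle has $\chi(F)=0$, then $F$ and $W/F$ are acyclic. Lemma 2 then gives $D(W)\le D(F)D(W/F)$. By induction on the rank, we may assume that $W$ is stable of slope $g-1$.

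Fix a square root $\kappa$ of $K$, with its induced metric. The bundle $W\otimes\kappa^{-1}$ is stable of degree zero, so by the Narasimhan–Seshadri theorem [NS] it comes from a unitary representation $\varrho$ of $\pi_1(X)$. (For $g\le1$ it is a line bundle, and this is elementary.) The resulting metric $h_0$ on $W$ has $I(W,h_0)=0$.

Write the given metric as $h_0e^\psi$ and put $h_u=h_0e^{u\psi}$. By Lemma 1, $\log D(W,h_u)$ has derivative zero at $u=0$. Since $\dot R=\bar\partial\partial_{h_u}\psi$, its second derivative is $-\frac1{2\pi}\|\partial_{h_u}\psi\|^2\le0$. It therefore suffices to bound $D(W,h_0)$.

Let $k_t$ be the heat kernel of the lift of $\square_\kappa$ to the universal cover, and let $\mathcal F$ be a fundamental domain. Identifying fibres by deck transformations,
$$\operatorname{Tr}e^{-t\square_W}=\sum_{\sigma\in\pi_1(X)}\operatorname{tr}\varrho(\sigma)\int_{\mathcal F}k_t(x,\sigma x)\,dA(x).$$
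We have $|\operatorname{tr}\varrho(\sigma)|\le\operatorname{rk}W$. For $t\le1$ we also have the Gaussian bound $|k_t(x,y)|\le Ct^{-1}e^{-c\operatorname{dist}(x,y)^2/t}$. Orbits grow at most exponentially, and the displacement of $\sigma\ne1$ is bounded below. Hence
$$\big|\operatorname{Tr}e^{-t\square_W}-\operatorname{rk}W\cdot\operatorname{Tr}e^{-t\square_\kappa}\big|\le C\operatorname{rk}W\cdot e^{-c/t}\qquad(t\le1).$$
The first three terms of (1) are thus $O(\operatorname{rk}W)$. The last term is negative. ∎

## 3. Proof of Theorem A

Fix a smooth nondecreasing function $\eta$ on $[0,\infty)$ that equals $s^2$ near zero and is constant beyond half the injectivity radius. For $x\in X$ and $0<\varepsilon\le1$, put
$$\rho_{x,\varepsilon}(y)=\varepsilon^2+\eta(\operatorname{dist}(x,y)).$$

### The model bundles

**Lemma 4.** *For each $x$ and $\varepsilon$ there is a Hermitian bundle $F$ of rank two with the following properties. It has $H^0(F)=0$, and its harmonic $(0,1)$-forms are spanned by one form $\sigma$ satisfying*
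$$|\sigma|^2=1/\rho_{x,\varepsilon}\ \text{ pointwise},\qquad D(F)\ge c\,\varepsilon\,\|\sigma\|^2.$$

*Proof.* Fix a point $p$ and a metric $h_N$ on $N=K(p)$. Then $h^0(N)=g$ and $h^1(N)=0$.

Given a disc in $X$, choose $g$ points in it at which evaluation is an isomorphism on both $H^0(N)$ and $H^0(K)$. Let $\alpha\in A^{0,1}(N^{-1})$ be supported in the disc and approximate a sum of point masses at these points. For a close enough approximation, the pairing $(s,v)\mapsto\int\alpha s\wedge v$ on $H^0(N)\times H^0(K)$ is nondegenerate. If $g=0$, take $\alpha=0$.

Let $0\to\mathcal O\to G\to N\to0$ be the extension defined by $\alpha$. Its connecting map is an isomorphism. Hence $H^1(G)=0$, and $H^0(G)$ is spanned by the section $1$ of $\mathcal O$.

Carry out this construction once and for all for two discs with disjoint closures. Given $x$, use the disc farther from $x$. Then $w=1/\rho_{x,\varepsilon}$ is at most $C$ on $\operatorname{supp}\alpha$.

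Put $\phi=\log w$ and give $G$ the metrics $h_u=w^u\oplus h_N$. Integrating Lemma 1 over $0\le u\le1$, with $\psi=\phi\,\pi_{\mathcal O}$, and using (3), we get
$$\log\frac{D(G,h_1)}{D(G,h_0)}=\log\frac{\int w\,dA}{\int dA}-\frac1{8\pi}\int|\nabla\phi|^2dA-\frac12\int\phi\,c_1(TX,\omega)-\frac1{2\pi}\int(w-1)|\alpha|_{h_0}^2dA.$$
The last two integrals are uniformly bounded. In geodesic polar coordinates about $x$,
$$\int|\nabla\phi|^2dA\le C+2\pi\int_0^1\frac{4s^2(s+Cs^3)}{(\varepsilon^2+s^2)^2}\,ds\le8\pi\log\frac1\varepsilon+C.$$
Therefore $D(G,h_1)\ge c\varepsilon\int w\,dA$. Take $F=(G,h_1)^\vee$, and let $\sigma$ correspond to $1$ under Serre duality. ∎

### Removing the cohomology

For a section $\xi$, write
$$V_\varepsilon(\xi,x)=\int_X|\xi|^2\rho_{x,\varepsilon}\,dA.$$
Let $\operatorname{Gram}(\xi)$ denote the $L^2$ Gram determinant of a tuple of sections.

**Lemma 5.** *Let $\xi_1,\dots,\xi_m$ be a basis of $H^0(E)$, let $x_1,\dots,x_m\in X$, and let $0<\varepsilon\le1$. There is a Hermitian bundle $W$ of rank $r+2m$ such that:*

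1. *$H^0(W)=0$;*
2. *$E^\vee$ is a Hermitian subbundle of $W^\vee$, and $H^0(W^\vee)=H^0(E^\vee)$;*
3. $\displaystyle D(E)\operatorname{Gram}(\xi)\le D(W)\prod_{j=1}^m\frac{C\,V_\varepsilon(\xi_j,x_j)}\varepsilon.$

*Proof.* Let $(F_j,\sigma_j)$ be the model at $(x_j,\varepsilon)$, and put $V_j=V_\varepsilon(\xi_j,x_j)$. Define an extension $W$ of $E$ by $F=\bigoplus F_j$ through the pointwise formula
$$\beta(s)=\sum_jV_j^{-1/2}\,\langle s,\xi_j\rangle\,\rho_{x_j,\varepsilon}\,\sigma_j.$$
Since $|\sigma_j|^2\rho_{x_j,\varepsilon}=1$, we have
$$\|\beta\|^2=m,\qquad\langle\beta s,\sigma_j\rangle_{L^2}=V_j^{-1/2}\langle s,\xi_j\rangle_{L^2}.$$
So the connecting map is an isomorphism, with
$$\det(\delta^*\delta)=\frac{\operatorname{Gram}(\xi)}{\prod_jV_j\|\sigma_j\|^2}.$$
The long exact sequence gives $H^0(W)=0$ and $h^1(W)=h^1(E)$, which proves 1 and 2. Lemmas 2 and 4 give 3. ∎

Apply Lemma 5 to $E$. Then apply it to $W^\vee$, using a basis $\xi'$ of $H^0(E^\vee)$, points $x'_j$ and a scale $\varepsilon'$. The resulting bundle is acyclic, of rank $r+2m_0+2m_1$. Lemma 3 yields
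$$D(E)\operatorname{Gram}(\xi)\operatorname{Gram}(\xi')\le C^{r+m_0+m_1}\prod_{j=1}^{m_0}\frac{V_\varepsilon(\xi_j,x_j)}\varepsilon\prod_{j=1}^{m_1}\frac{V_{\varepsilon'}(\xi'_j,x'_j)}{\varepsilon'}.\tag{4}$$
This also holds trivially for linearly dependent tuples.

Taking orthonormal bases and $\varepsilon=\varepsilon'=1$ already proves the original conjecture for curves. To obtain Theorem A, we choose localized sections.

### Localization and averaging

**Lemma 6.** *Let $\Pi(x,y)$ be the integral kernel of $P_0$. For every $(E,h)$,*
$$\iint|\Pi(x,y)|^2\operatorname{dist}(x,y)^2\,dA(x)\,dA(y)\le Cr,$$
*where $|\cdot|$ is the Hilbert–Schmidt norm.*

*Proof.* Fix a very ample line bundle $L$ and a basis $z_0,\dots,z_\ell$ of $H^0(L)$. Give $L$ the metric with $\sum|z_a|^2=1$. Put $m=h^0(E)$, and consider the nonnegative operator
$$T=\sum_az_aP_0z_a^*\quad\text{on }L^2(E\otimes L).$$
Its trace is $m$. Its range lies in $H^0(E\otimes L)$, which has dimension at most $m+r\deg L$. By Cauchy–Schwarz,
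$$\operatorname{Tr}T^2\ge\frac{m^2}{m+r\deg L}\ge m-r\deg L.$$
Computing $\operatorname{Tr}T^2$ from its kernel gives
$$\iint|\Pi(x,y)|^2\big(1-|\langle z(x),z(y)\rangle|^2\big)=m-\operatorname{Tr}T^2\le r\deg L.$$
Since $z$ defines an embedding in $\mathbb P^\ell$, the factor in parentheses is at least $c\operatorname{dist}(x,y)^2$. ∎

Choose a measurable orthonormal frame $e_1,\dots,e_r$ of $E$. Let $Y=X\times\{1,\dots,r\}$, with area times counting measure. For $y=(x,a)\in Y$, let $\xi_y\in H^0(E)$ represent the functional $s\mapsto\langle s(x),e_a(x)\rangle$.

For an orthonormal basis $s_1,\dots,s_m$ of $H^0(E)$,
$$\operatorname{Gram}(\xi_{y_1},\dots,\xi_{y_m})=\big|\det\langle s_i(x_j),e_{a_j}(x_j)\rangle\big|^2.$$
Expanding the determinant shows that its integral over $Y^m$ is $m!$. Lemma 6 gives
$$\int_YV_\varepsilon(\xi_y,x)\,dy\le m\varepsilon^2+Cr.$$

Insert these sections, and their analogues for $E^\vee$, into (4), and integrate. For $m=m_0$ take $\varepsilon^2=r/(r+m)$, and choose $\varepsilon'$ likewise for $m=m_1$. When $m\ge1$, the inequality $m!\ge(m/e)^m$ gives
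$$\frac{(m\varepsilon^2+Cr)^m}{\varepsilon^m\,m!}\le C^m\varepsilon^m\Big(1+\frac rm\Big)^m\le C^me^r\Big(1+\frac mr\Big)^{-m/2}.$$
This proves the first inequality of Theorem A. The second follows because $Cu-\frac u2\log(1+u)$ is bounded above for $u\ge0$. ∎

## 4. Proof of Theorem B

Let $E_+=\bigoplus_{a_i\ge-1}\mathcal O(a_i)$ and $E_-=E/E_+$, with the induced metrics. Since $H^1(E_+)=0=H^0(E_-)$, Lemma 2 gives $D(E)\le D(E_+)D(E_-^\vee)$. We may therefore assume $a_1\ge\dots\ge a_r\ge-1$.

Let $h_0$ be the split Fubini–Study metric. Give $\mathcal O(k)$ its Fubini–Study metric, and put
$$A(k)=\log\frac{D(E(k),h)}{D(E(k),h_0)},\qquad k\ge0.$$
We show that this sequence is concave and tends to zero. It is then nondecreasing, so $A(0)\le0$, as required. In rank one, this is a monotonicity of Szegő type like the one asked about in [F, §5].

**The limit.** Join $h_0$ to $h$ by a smooth path $h_u$. The first two terms of the Bergman kernel expansion [MM, Theorems 4.1.1–4.1.2] give
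$$\Pi_{E(k),h_u}(x,x)\,dA=I(E(k),h_u)+O(1/k),$$
uniformly in $x$ and $u$. As $P_1=0$, Lemma 1 implies $A(k)\to0$.

**Concavity.** Let $S_k=H^0(E(k))$. Let $G(k)$ be the logarithm of the determinant of the $L^2(h)$ inner product on $S_k$ relative to the $L^2(h_0)$ inner product. By Lemma 1, $A(k)-G(k)$ is affine in $k$.

Let $z_0,z_1$ be the standard sections of $\mathcal O(1)$, with $|z_0|^2+|z_1|^2=1$. For $k\ge1$ there is an exact sequence
$$0\to S_{k-1}\xrightarrow{\,s\mapsto(z_1s,-z_0s)\,}S_k\oplus S_k\xrightarrow{\ p\ }S_{k+1}\to0,\qquad p(s_0,s_1)=z_0s_0+z_1s_1.$$
The first map is an isometry. Write $T_h=pp^*$, with the adjoint taken for $h$. The quotient inner product on $S_{k+1}$ is $\langle T_h^{-1}\cdot,\cdot\rangle$. Hence
$$A(k+1)-2A(k)+A(k-1)=\log\det T_h-\log\det T_{h_0}.\tag{5}$$

Put $n_i=a_i+k+1$, $E_j=\bigoplus_{i\le j}\mathcal O(a_i)$ and $U_j=H^0(E_j(k+1))$, with $U_0=0$. Let $t_i$ be the trace of the compression of $T_h$ to $U_i\ominus U_{i-1}$. This space has dimension $n_i+1$.

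The map $p$ sends $H^0(E_j(k))^{\oplus2}$ into $U_j$. Because $|z_0|^2+|z_1|^2=1$, this restriction has squared Hilbert–Schmidt norm $h^0(E_j(k))$. Therefore
$$\sum_{i\le j}t_i\ge\sum_{i\le j}n_i,\qquad\text{with equality for }j=r.\tag{6}$$

For $h_0$, Schur's lemma and the same trace computation show that $T_{h_0}$ acts on the $i$-th block by $\mu_i=n_i/(n_i+1)$. Let $M$ act by $\mu_i$ on the $i$-th block for $h$, so that $\det M=\det T_{h_0}$. Since $\log x\le x-1$,
$$\log\det(M^{-1}T_h)\le\operatorname{Tr}(M^{-1}T_h-1)=\sum_i\frac{t_i-n_i}{\mu_i}.$$
The numbers $1/\mu_i$ are nondecreasing. By (6) and summation by parts, the last sum is at most zero. So (5) is nonpositive. ∎

## 5. Proof of Theorem C

From now on $d\ge2$. Constants may depend on all fixed data, but not on $n$. We construct metrics whose curvature is large, oscillating and nearly degenerate. The degeneracy makes the contribution of small eigenvalues negligible.

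### The constant-curvature model

Consider a line bundle on Euclidean $\mathbb C^d$ with curvature $\frac12\sum b_j\,dz_j\wedge d\bar z_j$. By Mehler's formula [MM, §1.6], the pointwise heat trace on $(0,p)$-forms is
$$H_p(b,t)=(2\pi)^{-d}\prod_{j=1}^d\frac{b_j}{1-e^{-tb_j}}\cdot e_p(e^{-tb_1},\dots,e^{-tb_d}).$$
Here $e_p$ is the elementary symmetric polynomial, and a factor with $b_j=0$ means $1/t$.

On $X$, Hodge theory gives
$$Z_q(t)=\sum_{p<q}(-1)^{q-1-p}\big(\operatorname{Tr}e^{-t\square_p}-h^p(E)\big).\tag{7}$$
When $b_d=0$, the corresponding alternating sum of the $H_p$ telescopes to
$$\theta_q(b,t)=\frac1{(2\pi)^dt}\prod_{j<d}\frac{b_j}{1-e^{-tb_j}}\cdot e_{q-1}(e^{-tb_1},\dots,e^{-tb_{d-1}}).$$

Expanding $e_{q-1}$ produces factors $\pm b_j/(1-e^{\mp tb_j})$, each lying between $0$ and $|b_j|+1/t$. Thus $\theta_q=O(1/t)$ at infinity. It follows that $\theta_q(b,\cdot)$ is admissible, uniformly for bounded $b$, and that $a(\theta_q)$ and $\Lambda(\theta_q)$ are continuous in $b$. Moreover,
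$$\theta_q(cb,t)=c^d\theta_q(b,ct)\qquad(c>0),\tag{8}$$
and $a(\theta_q(b,\cdot))$ is a homogeneous polynomial of degree $d$ in $b$.

Set $\mathcal L=a$ if $d$ is even, and $\mathcal L=\Lambda$ if $d$ is odd.

**Lemma 7.** *There is $k\in\{1,2\}$ with $k<d$ and $\mathcal L(t^{k-d}\coth^kt)>0$.*

*Proof.* For $d=2$, take $k=1$; the constant term is $1/3$.

For even $d\ge4$, let $c$ be the coefficient of $t^{d-1}$ in $\coth t$. It is a nonzero multiple of the $d$-th Bernoulli number, so $c\ne0$. Since $\coth^2=1-\coth'$, the constant terms for $k=1$ and $k=2$ are $c$ and $(1-d)c$. One of them is positive.

For odd $d$, the constant terms vanish by parity. Then $\mathcal L=-J_k$, where $J_k$ is the Hadamard finite part of $\int_0^\infty t^{k-d-1}\coth^kt\,dt$. The integrand of $J_1$ is even. Indenting the real axis at zero and closing the contour in the upper half-plane gives
$$J_1=\pi i\sum_{m\ge1}(i\pi m)^{-d}=(-1)^{(d-1)/2}\pi^{1-d}\zeta(d)\ne0.$$
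Using $\coth^2=1-\coth'$ and integrating by parts gives $J_2=(1-d)J_1$. The boundary term $t^{1-d}\coth t$ is odd, so it has no finite part at zero. Again one choice of $k$ works. ∎

### The metrics

Fix $k$ as in Lemma 7. Take a coordinate ball with coordinates $z_j=x_j+iy_j$, such that $\omega$ is Euclidean at the centre $o$.

Let $f$ be a smooth real function with $f(s+\pi)=-f(s)$ and $|f''|\le2$. For $x$ in the ball and $s\in(\mathbb R/2\pi\mathbb Z)^k$, let $b(x,s)$ be the eigenvalues relative to $\omega(x)$, normalized as above, of
$$\tfrac12\sum_{j\le k}f''(s_j)\,dz_j\wedge d\bar z_j.$$
At least one eigenvalue is zero, and we list it last. Let $\bar\theta_{q,x}(t)$ be the average of $\theta_q(b(x,s),t)$ over $s$.

Shifting all $s_j$ by $\pi$ reverses the sign of $b$. Hence
$$a(\bar\theta_{q,x})=0\quad\text{for all }x,\text{ if }d\text{ is odd}.\tag{9}$$
At $o$ the eigenvalues are $f''(s_j)$, and their signs can be reversed separately. This gives
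$$\bar\theta_{q,o}(t)=(2\pi)^{-d}\binom{d-1}{q-1}t^{k-d}\left(\frac1{2\pi}\int_0^{2\pi}\frac{f''(s)}2\coth\frac{tf''(s)}2\,ds\right)^k.$$

Choose $f$ so that $|f''|=2$ outside a set of sufficiently small measure in each period. Lemma 7 and dominated convergence give $\mathcal L(\bar\theta_{q,o})>0$. By continuity, $\mathcal L(\bar\theta_{q,x})>0$ for all $q$ and all $x$ in a neighbourhood of $o$.

Fix a nonzero smooth cutoff $0\le\chi\le1$ supported in that neighbourhood. Define
$$\varphi_n=2n\chi\sum_{j\le k}f(n^2x_j),\qquad h_n=e^{-\varphi_n}h_0,\qquad B=n^5.$$
The curvature of $h_n$ is
$$\frac B2\,\chi\sum_{j\le k}f''(n^2x_j)\,dz_j\wedge d\bar z_j\otimes\operatorname{Id}_E+O(n^3).\tag{10}$$

Fix $q$, and let $Z_{q,n}$ be the trace $Z_q$ for $h_n$. Put
$$\Theta_n(t)=B^{-d}Z_{q,n}(t/B),\qquad\Theta(t)=r\int_X\operatorname{avg}_s\theta_q\big(\chi(x)b(x,s),t\big)\,dV(x),$$
where $\chi b=0$ off the support of $\chi$. Both $a$ and $\Lambda$ vanish on $t^{-d}$. So (2), (8) and (9) give
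$$\mathcal L(\Theta)=r\int\chi^d\,\mathcal L(\bar\theta_{q,x})\,dV>0.\tag{11}$$
Also, by (2),
$$B^{-d}\log D_q(E,h_n)=a(\Theta_n)\log B+\Lambda(\Theta_n).\tag{12}$$
It remains to pass to the limit in (12).

### Bounded times

**Lemma 8.** *Uniformly in $n$,*
$$\Theta_n(t)=\sum_{j=0}^da_{j,n}t^{j-d}+O(t)\qquad(0<t\le1).$$
*The $a_{j,n}$ converge to the coefficients of $\Theta$, and $\Theta_n(t)\to\Theta(t)$ for every $t>0$. If $d$ is odd, then $a(\Theta_n)=O(n^{-1/2})$.*

*Proof.* The operator $\square/B$ is the Dolbeault Laplacian for $B\omega$, whose volume form is $B^ddV$. In this metric the injectivity radius tends to infinity, and the Riemann tensor and its derivatives are $O(B^{-1})$. The curvature of $h_n$ is bounded, and its $m$-th covariant derivative is
$$O(n^{5+2m}B^{-1-m/2})=O(n^{-m/2}).$$

By the Weitzenböck formula, $2\square_p/B$ is a connection Laplacian plus a curvature endomorphism. These operators therefore have uniformly bounded geometry. Their on-diagonal small-time expansions have uniform remainders, and the coefficients are universal polynomials in the curvatures and their covariant derivatives [BGV, Chapter 2]. With (7), this proves the first assertion.

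Work in normal coordinates and radial gauge at any point $x$. By (10), on each ball of fixed radius the coefficients of $\square_p/B$ differ from those of $r$ copies of the constant-curvature model with
$$b=\chi(x)\,b\big(x,(n^2x_1,\dots,n^2x_k)\big)$$
by $O(n^{-1/2})$ in every $C^m$ norm, uniformly in $x$. In particular, the local heat coefficients differ from those of $rH_p(b,\cdot)$ by $O(n^{-1/2})$.

For fixed $t$, the pointwise heat trace differs from $rH_p(b,t)$ by $o(1)$, uniformly in $x$. This is the localization argument of [MM, §1.6]. By finite propagation speed, the coefficients outside a ball of radius $R$ affect the diagonal heat kernel by an amount tending uniformly to zero as $R\to\infty$. For fixed $R$, Duhamel's formula gives continuity in the coefficients inside the ball.

The phases $(n^2x_1,\dots,n^2x_k)$ equidistribute modulo $2\pi$. More precisely, if $\Phi(x,s)$ is smooth and compactly supported in $x$, integration by parts gives
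$$\int\Phi(x,n^2x_1,\dots,n^2x_k)\,dV=\int\operatorname{avg}_s\Phi(x,s)\,dV+O(n^{-2}).$$
Apply this to the model traces and to their expansion coefficients, after subtracting their values at $b=0$. These are smooth functions of the curvature matrix. We obtain both convergence statements, and $a(\Theta_n)=a(\Theta)+O(n^{-1/2})$. For odd $d$, (9) gives $a(\Theta)=0$. ∎

### Small eigenvalues

Let $N_n(\mu)$ count the eigenvalues of $\square/B$ on $\mathcal E^q$, for the metric $h_n$, that are at most $\mu$.

**Lemma 9.** *We have $N_n(\mu)=0$ for $\mu<e^{-Cn}$, and*
$$N_n(\mu)\le CB^d\mu\qquad(n^{-2}\le\mu\le1).$$

*Proof.* As in Dodziuk's argument for the de Rham complex [Dz], the eigenvalues of $\square$ on $\mathcal E^q$ are the min–max values of
$$\frac{\|v\|^2}{\inf\{\|u\|^2:\bar\partial u=v\}},\qquad v\in\mathcal E^q.$$
This expression involves no derivatives of the metrics. Since $|\varphi_n|\le Cn$, the first assertion follows.

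The same characterization lets us replace $\omega$ and $h_0$ by any fixed Hermitian metrics, changing the eigenvalues by factors bounded independently of $n$. We may thus assume that, on a ball $U$ containing $\operatorname{supp}\chi$, the metric $\omega$ is Euclidean and $E$ has an $h_0$-orthonormal holomorphic frame. It suffices to count, for any fixed $C_1$, the eigenvalues at most $C_1\mu B$ of
$$Q(u)=\|\bar\partial u\|^2+\|\bar\partial^*u\|^2$$
on all $(0,q)$-forms.

First let $u$ be supported in $U$, with components $u_J$ in the standard orthonormal coframe. Put
$$Y_j=\sqrt2\,\partial/\partial\bar z_j,\qquad b_{jl}=2\,\partial^2\varphi_n/\partial z_j\partial\bar z_l.$$
For the weight $e^{-\varphi_n}$ we have $[Y_j,Y_j^*]=b_{jj}$. Moreover $b_{jj}=O(B)$, while $b_{jl}=O(n^3)$ for $j\ne l$. Since $k<d$, we also have $b_{dd}=O(n)$. The Morrey–Kohn–Hörmander identity therefore gives
$$Q(u)\ge\sum_J\Big(\sum_{j\notin J}\|Y_ju_J\|^2+\sum_{j\in J}\|Y_j^*u_J\|^2\Big)-Cn^3\|u\|^2.$$

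Let $\nabla_j=(\nabla_{x_j},\nabla_{y_j})$ be the Chern derivatives in the $j$-th complex direction. Then $\|Y_jv\|^2+\|Y_j^*v\|^2=\|\nabla_jv\|^2$. Each of the two summands is thus at least
$$\tfrac12\|\nabla_jv\|^2-\tfrac12\sup|b_{jj}|\,\|v\|^2.$$
Multiply the nonnegative terms with $j<d$ by $\mu\le1$ before applying this bound. Since $n^3\le\mu B$, we obtain
$$Q(u)\ge\frac12\Big(\mu\sum_{j<d}\|\nabla_ju\|^2+\|\nabla_du\|^2\Big)-C\mu B\|u\|^2.\tag{13}$$

The form in parentheses defines a magnetic Dirichlet Laplacian on $U$ for a constant anisotropic metric. By the diamagnetic inequality, its heat trace at time $\tau$ is at most $C\mu^{1-d}\tau^{-d}$. Take $\tau=(\mu B)^{-1}$. Then (13) shows that, on forms supported in $U$, the number of eigenvalues of $Q$ below any fixed multiple of $\mu B$ is $O(\mu B^d)$.

On forms supported outside $\operatorname{supp}\chi$, both $Q$ and the norm are independent of $n$. Weyl's bound makes the corresponding count $O((\mu B)^d)$, which is also $O(\mu B^d)$.

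Finally, choose fixed cutoffs with $\chi_1^2+\chi_2^2=1$, supported in these two regions. The map $u\mapsto(\chi_1u,\chi_2u)$ is an isometry, and
$$Q(\chi_1u)+Q(\chi_2u)\le2Q(u)+C\|u\|^2.$$
The min–max principle completes the proof. ∎

### Conclusion

For $\mu\ge1$, Lemma 8 gives $N_n(\mu)\le eB^d\Theta_n(1/\mu)\le CB^d\mu^d$. Together with Lemma 9, this yields
$$N_n(\mu)\le CB^d(n^{-2}+\mu+\mu^d)\qquad(\mu>0).$$
Consequently, for $T\ge1$,
$$\int_T^\infty\Theta_n(t)\frac{dt}t=B^{-d}\int_{e^{-Cn}}^\infty N_n(\mu)e^{-T\mu}\frac{d\mu}\mu\le C\Big(\frac1n+\frac1T\Big).$$
On $(0,T]$, Lemma 8 and the monotonicity of $\Theta_n$ permit dominated convergence in (1). Hence $\Lambda(\Theta_n)\to\Lambda(\Theta)$.

If $d$ is even, (12) now gives
$$\log D_q(E,h_n)\sim5\,a(\Theta)\,n^{5d}\log n.$$
If $d$ is odd, then $a(\Theta_n)\log B\to0$ by Lemma 8, and so
$$\log D_q(E,h_n)\sim\Lambda(\Theta)\,n^{5d}.$$
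In each case the constant is positive by (11). ∎
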